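\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\begin{document}

\begin{abstract}
This article concerns the singular limit of the Allen--Cahn equation for vector-valued maps and potentials with finitely many nondegenerate wells. In the scalar case, an energy bound forces the limit to be a Brakke flow, and a stationary varifold if the solutions do not depend on time. We show that both statements fail for systems. The first fails in the plane for all potentials near a given one, and in dimension three it fails even for well-prepared initial data. The second, which Bethuel proved in dimension two, fails in dimension three. Our approach adapts the connectedness and symmetry arguments that J.~Chen and P.~Gaspar \cite{CG} used to select gradient flows of the Allen--Cahn energy.
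\end{abstract}

\title[Limit interfaces of Allen--Cahn systems]{Limit interfaces of the vectorial Allen--Cahn equation need not move by mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We consider the \emph{vectorial parabolic Allen--Cahn equation}
\begin{equation}\label{PAC}
\partial_t u=\Delta u-\e^{-2}\nabla W(u), \tag{PAC}
\end{equation}
where $u$ takes values in $\R^m$ and $W\geq0$ vanishes at finitely many nondegenerate wells. It is the gradient flow of the energy with density $e=\frac\e2|\nabla u|^2+\frac1\e W(u)$, and it is the usual diffuse model for grain boundaries and for multiphase \emph{mean curvature flow} (MCF).

For $m=1$ and a double-well potential, the limit $\e\downarrow0$ is well understood. By the work of Ilmanen \cite{Ilm}, Soner \cite{Son} and Tonegawa \cite{Ton}, the energy measures of bounded solutions with bounded energy converge to a Brakke flow. Hutchinson and Tonegawa \cite{HT} proved that time-independent solutions converge to a stationary varifold. These results rest on versions of Modica's gradient bound, which is false for systems \cite{Smy}.

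For $m\geq2$, Baldo \cite{Bal} identified the $\Gamma$-limit of the energy, and Bronsard and Reitich \cite{BR} derived multiphase MCF formally. Laux and Simon \cite{LS} proved convergence to a distributional MCF for well-prepared data, under the assumption that the time-integrated energies converge to that of the limit partition. Fischer and Marveggio \cite{FM} removed this assumption for a class of potentials, for as long as a strong solution exists. For time-independent solutions, Bethuel \cite{Bet} proved that the limit interface carries a stationary varifold when the domain has dimension two. To our knowledge, it has remained open whether the convergence to MCF holds unconditionally, and whether Bethuel's theorem holds in higher dimensions.

We answer both questions in the negative. Write $(r,\theta,z)$ for cylindrical coordinates, $a=(1,0,\dots,0)\in\R^m$, and $\mu_t$ for a subsequential limit of the measures $e(\cdot,t)\,dx$. Consider on $\R^2$ the potential
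\[W_*(u)=\tfrac14(1-|u|^2)^2+\tfrac1{18}u_2^2,\]
whose surface tension is $\sigma=50/81$. Let $\cW_\eta$ be the set of smooth functions $W$ with $W(\pm a)=0$, $\nabla W(\pm a)=0$ and $\|W-W_*\|_{C^2(\R^2)}\leq\eta$. No symmetry is required of $W$.

\begin{thm}\label{thm1}
For every $\delta>0$ there is $\eta>0$ with the following property. For each $W\in\cW_\eta$ there are solutions $u_j:\R^2\times[0,\infty)\to\R^2$ of \eqref{PAC}, with $\e_j\downarrow0$, $|u_j|\leq2$ and bounded energy, such that
\begin{enumerate}
\item[(i)] $\mu_0$ is the length measure of the unit circle times a constant $\leq\sigma+\delta$;
\item[(ii)] $\mu_t(\{r^2>1-2t\})>0$ for a set of times $t\in(0,\frac18)$ of positive measure.
\end{enumerate}
In particular, $\{\mu_t\}$ is not a Brakke flow.
\end{thm}

These initial data carry a small excess of energy. Data are \emph{well prepared} if they converge in $L^1$ to a partition $\chi_0$ and their energies converge to the sharp interface energy $\cE(\chi_0)$, defined in Section \ref{sec:prelim}. In dimension three this condition does not prevent the failure.

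\begin{thm}\label{thm2}
Let $W(u)=\frac12|u|^2(1-|u|^2)^2+\frac1{200}(u_2^2+u_3^2)$ on $\R^3$, with wells $-a,0,a$. There are $\alpha\in(0,1)$ and $T\in(0,\frac18)$ such that the following holds for all small $\ell>0$. On $M_\ell=\R^2\times(\R/\ell\Z)$, let $g(z)=\alpha\ell\sin^2(\pi z/\ell)$ and
\[\chi_0=-a\ \text{ on }\{r<1\},\qquad \chi_0=0\ \text{ on }\{1<r<1+g\},\qquad \chi_0=a\ \text{ on }\{r>1+g\}.\]
There are solutions $u_j$ of \eqref{PAC}, with $\e_j\downarrow0$ and well-prepared data converging to $\chi_0$, such that every subsequential limit $\chi$ of $u_j$ satisfies:
\begin{enumerate}
\item[(i)] for some $t\in(0,T]$, we have $\chi(\cdot,t)\neq a$ on a subset of $\{r^2>(1+\ell)^2-2t\}$ of positive measure;
\item[(ii)] $\liminf_j\int_0^T\!\int_{M_\ell}e\,dx\,dt>\int_0^T\cE(\chi(\cdot,t))\,dt$ along the subsequence.
\end{enumerate}
\end{thm}

By (i), the interfaces of $\chi$ cross a cylinder which initially encloses them and moves by mean curvature. Hence no Brakke flow that starts on the interfaces of $\chi_0$ contains them, whatever its density. By (ii), the energy convergence assumed in \cite{LS} does not follow from well-preparedness.

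\begin{thm}\label{thm3}
Let $W(u)=\frac14(1-|u|^2)^2+\frac1{18}(u_2^2+u_3^2)$ on $\R^3$. There are a bounded domain $\Omega\subset\R^3$ and solutions of $\e_j^2\Delta u_j=\nabla W(u_j)$ in $\Omega$, with $\e_j\downarrow0$, $|u_j|\leq1$ and bounded energy, whose energy measures converge to a positive smooth density on a properly embedded smooth surface $\Sigma\subset\Omega$ with nowhere vanishing mean curvature. In particular, $\Sigma$ supports no nonzero stationary $2$-varifold.
\end{thm}

\subsection*{Outline of the proof}
Suppose a circular transition layer oscillates along the circle with wavelength of order $\e$. Its tension is then smaller than its energy, by the amount $\tau=\e r^{-2}|\partial_\theta u|^2$, and it shrinks more slowly than MCF. The difficulty is to keep $\tau$ bounded below for a time of order one, since such oscillations can relax in a time of order $\e^2$.

Chen and Gaspar \cite{CG} keep a gradient flow away from the two constant minimizers in two ways: by the connectedness of a path of initial data, and by a symmetry. They then identify its limit from a gap among the critical values. For Theorem \ref{thm1} we run the connectedness argument inside the layer, with the two minimizing one-dimensional profiles in the role of the constants. A gap above $\sigma$ shows that the selected solution is not one-dimensional. For Theorems \ref{thm2} and \ref{thm3} we use a symmetry. In Theorem \ref{thm2} the oscillating layer has vanishing area at $t=0$, and a calibration argument shows that it spreads in a short time.

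Several ingredients come from elsewhere. Stationary layers that switch between two profiles were constructed in \cite{ABG,Sch}, and periodic ones, called pseudo-profiles, are discussed in \cite{Bet}. That a current along a string or a wall lowers its tension is known in physics \cite{Wit,BS}. The use of the stress tensor in place of a varifold goes back to \cite{AS}, and our calibration is modelled on the relative energies of \cite{FLS,FM}.

\subsection*{Organization}
Section \ref{sec:prelim} collects identities and facts about one-dimensional profiles. Section \ref{sec:flows} contains the connectedness argument. In Section \ref{sec:limit} we estimate the speed of a circular layer and prove Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:sym}.

\subsection*{Notation}
The letters $c,C$ denote positive constants that do not depend on $\e$.
\begin{center}
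\begin{tabular}{ll}
$\langle f\rangle(r)$ & mean of $f$ with respect to $\theta$ (and $z$, on $M_\ell$).\\[2pt]
$\int f$ & on $\R^2$ or $M_\ell$, the normalized integral $\int_0^\infty\langle f\rangle\,r\,dr$.\\[2pt]
$E(t)$, $D(t)$ & the energy $\int e$ and the dissipation $\int\e|u_t|^2=-E'(t)$.\\[2pt]
$\tau$ & $\e r^{-2}|u_\theta|^2$, so that $0\leq\tau\leq2e$.\\[2pt]
$\rho(u)$ & distance from $u$ to the set of wells.\\[2pt]
$J_W(p)$ & energy $\int(\frac12|p'|^2+W(p))\,dx$ of a path $p$.
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{The equation, limit interfaces and convergence}

\begin{defi}
A \emph{potential} is a smooth function $W:\R^m\to[0,\infty)$ with finitely many zeros, all in $B_2$ and with $D^2W>0$ at each, such that $u\cdot\nabla W(u)\geq0$ for $|u|\geq2$. A \emph{connection} is a nonconstant solution of $q''=\nabla W(q)$ on $\R$ with finite energy. It tends to wells at $\pm\infty$, and it is \emph{heteroclinic} if they differ. We write $d_W$ for the distance of the metric $\sqrt{2W}\,|du|$.
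\end{defi}

On $\overline B_2$ we have $c\rho^2\leq W\leq C\rho^2$. There is $\rho_*>0$ such that the balls of radius $\rho_*$ about the wells $p$ have disjoint closures, and $(u-p)\cdot\nabla W(u)\geq c|u-p|^2$ in each of them. For small $\eta$, all $W\in\cW_\eta$ are potentials, with uniform constants.

Our initial data on $\R^2$ or $M_\ell$ are Lipschitz, satisfy $|u|\leq2$, and equal a well for large $r$. By standard parabolic theory the solution is global, unique and smooth for $t>0$. It satisfies $|u|\leq2$, tends to the well exponentially as $r\to\infty$, and depends continuously in $H^1$ on time and on the data. A bound $|\nabla u|\leq C/\e$ at $t=0$ persists with a larger constant. Direct computation gives
\begin{gather}
\frac d{dt}\int\phi e=\int\big(\phi_te-\phi\,\e|u_t|^2-\e\,u_t\cdot\partial_{\nabla\phi}u\big),\label{energy}\\
\textstyle\sum_k\partial_k\big(e\,\delta_{ik}-\e\,\partial_iu\cdot\partial_ku\big)=-\e\,u_t\cdot\partial_iu.\label{stress}
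\end{gather}
We will always have $E(0)\leq1$, so that $\int_0^t\sqrt D\leq\sqrt t$. If $\omega(x)\geq0$ is bounded and $1$-Lipschitz, and $\psi$ is a Lipschitz function on the target with $|\nabla\psi|\leq C\sqrt W$, then
\begin{equation}\label{cont}
\frac d{dt}\int\omega e\leq\sqrt{2D},\qquad\int|\partial_t\psi(u)|\leq C\sqrt D.
\end{equation}

For a $BV$ map $\chi$ with values in the wells, $\cE(\chi)$ is the sum, over pairs of wells $\{p,p'\}$, of $d_W(p,p')$ times the area of the interface between $\{\chi=p\}$ and $\{\chi=p'\}$. We recall the following facts.

\begin{thm*}[\cite{Bal,Ilm,LS}]
Let $u_j$ be solutions as above, with $\e_j\downarrow0$ and bounded energy. Along a subsequence, $u_j\to\chi$ in $C([0,T];L^1_{loc})$ for every $T$, where $\chi$ takes values in the wells, and $e\,dx\to\mu_t$ for every $t$. The interfaces of $\chi(\cdot,t)$ lie in the support of $\mu_t$. Moreover,\[\cE(\chi(\cdot,t))\leq\liminf_j\int\max_p|\nabla d_W(u_j(\cdot,t),p)|\,dx\leq\liminf_j\int e(\cdot,t)\,dx.\]
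\end{thm*}

We also use the avoidance principle \cite[Section 10]{IlmER}: a Brakke flow of codimension one whose initial support is a compact subset of $\{r\leq R\}$ is supported in $\{r^2\leq R^2-2t\}$ at time $t$.

\subsection{Connections}
For $0<\gamma<\frac12$ let $V_\gamma(v,w)=\frac14(1-v^2-w^2)^2+\frac\gamma2w^2$, so that $W_*=V_{1/9}$. This potential has the classical connections \cite{Mon,STB}
\[b^\pm_\gamma(x)=\big(\tanh(\sqrt\gamma x),\ \pm\sqrt{1-2\gamma}\,\sech(\sqrt\gamma x)\big).\]
Their energy is $\sigma(\gamma)=2\sqrt\gamma\,(1-\frac23\gamma)$. Note that $\sigma'(\gamma)>0$ and $\sigma=\sigma(1/9)$.

\begin{lem}\label{bloch}
We have $d_{V_\gamma}(-a,a)=\sigma(\gamma)$. Every minimizing sequence of paths from $-a$ to $a$ subconverges in $H^1$, after translations, to $b_\gamma^+$ or $b_\gamma^-$. There is $\delta_0=\delta_0(\gamma)>0$ such that no finite family of connections that includes a heteroclinic one has total energy in $(\sigma(\gamma),\sigma(\gamma)+\delta_0]$.
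\end{lem}

\begin{proof}
Let $J=J_{V_\gamma}$, $b=b^\pm_\gamma$ and $Q=1-|b|^2$. After a translation, a finite energy path from $-a$ to $a$ is $b+h$, with $h\in H^1$ and $h_1(0)=0$. Expanding,
\[J(b+h)-J(b)=\frac12\int(h_1'^2-Qh_1^2)+\frac12\int(h_2'^2+(\gamma-Q)h_2^2)+\frac14\int(2b\cdot h+|h|^2)^2.\]
The first two integrals equal $\int b_i^2|(h_i/b_i)'|^2$, for $i=1,2$. So the right side is nonnegative, and it vanishes only if $h_1=0$ and $h_2\in\{0,-2b_2\}$. Its quadratic part is positive for $h\neq0$ and is a compact perturbation of a coercive form. Hence it is coercive on $\{h_1(0)=0\}$, and $b^\pm_\gamma$ are isolated connections modulo translation.

Normalize a minimizing sequence in the same way. A local weak limit has energy at most $\sigma(\gamma)$. It runs from $-a$ to $a$, since otherwise the sequence would contain a detour of definite cost. So it is $b_\gamma^\pm$, no energy is lost, and the convergence is strong. Therefore no heteroclinic connection has energy slightly above $\sigma(\gamma)$. Finally, every connection leaves the $\rho_*$-neighborhood of the wells, so the energies of all connections have a positive lower bound.
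\end{proof}

The next lemma describes almost stationary layers that are almost one-dimensional.

\begin{lem}\label{split}
Let $V$ be a potential, $H>0$ and $R_j\to\infty$. Let $U_j:[-2R_j,2R_j]\times[0,H]\to\overline B_2$ be smooth, with bounded energy $\iint(\frac12|\nabla U_j|^2+V(U_j))\,dx\,dy$. Suppose that the energy in $\{|x|\geq R_j\}$ and the $L^2$ norms of $\partial_yU_j$ and $\Delta U_j-\nabla V(U_j)$ tend to zero. Then, along a subsequence, there are paths $p_j(x)$ with $\|U_j-p_j\|_{L^2}\to0$ and connections $q_1,\dots,q_k$, $k\geq0$, such that:
\begin{enumerate}
\item[(i)] for every closed interval $I\subset(0,H)$, the energy in $\{y\in I\}$ tends to $|I|\sum_iJ_V(q_i)$;
\item[(ii)] the distance from $p_j(x)$ to the union of the wells and the images of the $q_i$ tends to zero uniformly;
\item[(iii)] if two different wells are limits of values of $p_j$, then some $q_i$ is heteroclinic.
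\end{enumerate}
\end{lem}

\begin{proof}
Let $p_j$ be the average of $U_j$ in $y$ against a fixed smooth probability density compactly supported in $(0,H)$. The Poincar\'e inequality gives $U_j-p_j\to0$ in $L^2$. Integrating by parts once in $y$, we get $f_j:=p_j''-\nabla V(p_j)\to0$ in $L^2$. Hence $\Delta(U_j-p_j)\to0$ in $L^2$, and by the Caccioppoli inequality $\nabla(U_j-p_j)\to0$ in $L^2([-R_j,R_j]\times I)$. It remains to study $p_j$.

A point where $\rho(p_j)\geq\rho_*$ has a definite amount of energy within distance one. So, along a subsequence, all such points lie within a bounded distance of $k$ mutually diverging centers. About each center, $p_j$ converges in $C^1_{loc}$ to a connection $q_i$. Remove the intervals of a large radius $R$ about the centers, and cut the two ends at points of $\{|x|\geq R_j\}$ where $|p_j'|+\rho(p_j)\to0$. On each remaining interval, $p_j$ stays within $\rho_*$ of a single well $p$. Multiplying the equation by $p_j-p$, we bound its energy there by $C\|f_j\|^2_{L^2}$ plus boundary terms. These vanish as $j\to\infty$ and then $R\to\infty$. So the $q_i$ form a chain that carries all the energy. Since the $q_i$ do not reach a well in finite time, the three statements follow.
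\end{proof}

\section{Gradient flows between two connections}\label{sec:flows}

In this section the domain is $\R^2$. Fix $\delta>0$; we may assume $\delta\leq\min\{\delta_0(1/9),1/3\}$. For $L\geq2$ and $s\in[-1,L]$ put
\[U^s(x,y)=\Big(\tanh\frac x3,\ c_s(y)\frac{\sqrt7}3\sech\frac x3\Big),\qquad c_s(y)=\max\big\{-1,\min\{1,s-\dist(y,L\Z)\}\big\}.\]
This family joins $b^-=b^-_{1/9}$ to $b^+=b^+_{1/9}$. Since $|c_s|<1$ on a set of length at most $4$ in each period, the mean over $y$ of the $W_*$-energy of $U^s$ is at most $\sigma+C/L$. We fix $L$ with $C/L\leq\delta/2$.

For $\e=2\pi/(nL)$, with $n$ a large integer, cut $U^s$ off so that it equals $\pm a$ for $\pm x\geq\e^{-1/2}$. Let $u^s$ be the solution of \eqref{PAC} with initial data $U^s(\e^{-1}\log r,\e^{-1}\theta)$. It is $2\pi/n$-periodic in $\theta$. If $W\in\cW_\eta$ and $\eta,\e$ are small, then $E(0)\leq\sigma+\delta$ for all $s$. At the endpoints $s=-1,L$ we have $E(0)\to\sigma$ as $\eta,\e\to0$.

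We call $u^s(\cdot,t)$ an \emph{$\eta$-slice} if $W\in\cW_\eta$, $\e\leq\eta$ and $t\leq\eta$. Let $N=\{\frac9{10}\leq r\leq\frac{11}{10}\}$ and
\[\Theta(u)=\int\e^{-1}u_2|u_2|.\]

\begin{lem}\label{slices}
There are $0<\eta_2<\eta_1$ such that:
\begin{enumerate}
\item[(i)] every $\eta_1$-slice with $E\leq\sigma+\eta_1$ has $\Theta\neq0$;
\item[(ii)] every $\eta_2$-slice with $t>0$, $E\geq\sigma+\eta_1$ and $\e^2D\leq\eta_2$ has $\int_N\tau\geq\eta_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a sequence of $\eta$-slices with $\eta\to0$, and write them as $U_j(x,y)$ in the coordinates $x=\e^{-1}\log r$, $y=\e^{-1}\theta$. Then
\[E=\frac1L\int_0^L\!\!\int_\R\Big(\frac12|\nabla U_j|^2+r^2W(U_j)\Big)dx\,dy,\qquad\Delta U_j=r^2\big(\nabla W(U_j)+\e^2u_t\big).\]
Apply \eqref{cont} with $\omega=\min\{|r-1|,1\}$ and $\psi=3u_1-u_1^3$. It shows that the energy concentrates on $\{r=1\}$, and that the slices converge in $L^1_{loc}$ to $\operatorname{sign}(r-1)\,a$. Hence there are $R_j\to\infty$, with $\e_jR_j\to0$, such that the energy in $\{|x|\geq R_j\}$ tends to zero, and points $-R_j<x_j^-<x_j^+<R_j$ with $U_j(x_j^\pm,\cdot)\to\pm a$ in $L^1(0,L)$.

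If (i) fails, we can take such a sequence with $\limsup E\leq\sigma$ and $\Theta=0$. The terms $\frac12|\partial_xU_j|^2+r^2W$ already contribute $\sigma-o(1)$ on $[x_j^-,x_j^+]$. So the energy outside this interval and $\|\partial_yU_j\|_{L^2}$ tend to zero. The mean $p_j$ of $U_j$ in $y$ satisfies $U_j-p_j\to0$ in $L^2$. By Jensen's inequality, and since $\sqrt{W_*}$ is Lipschitz on $\overline B_2$, the restrictions of $p_j$ to $[x_j^-,x_j^+]$ extend to a minimizing sequence for $J_{W_*}$. Lemma \ref{bloch} gives $|\Theta|\to\int(b_2^+)^2dx>0$, a contradiction.

If (ii) fails, we can take such a sequence with $E\geq\sigma+\eta_1$, $\e^2D\to0$ and $\int_N\tau\to0$. Lemma \ref{split} applies with $V=W_*$, $H=3L$ and $I=[L,2L]$. It gives a family of connections, one of them heteroclinic, with total energy in $[\sigma+\eta_1,\sigma+\delta]$. This contradicts Lemma \ref{bloch}.
\end{proof}

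\begin{prop}\label{threshold}
There is $\eta\in(0,\frac18)$ such that, for every $W\in\cW_\eta$ and all large $n$, one of the solutions $u^s$ satisfies $\int_0^\eta\!\int_N\tau\,dt\geq\eta\,\eta_2/2$.
\end{prop}

\begin{proof}
Take $\eta\leq\eta_2$ so small that $E(0)\leq\sigma+\eta_1$ for $s=-1,L$ and large $n$. By Lemma \ref{slices}(i), $\Theta$ does not vanish along these two solutions for $t\in[0,\eta]$. Therefore
\[\Theta(u^{-1}(\cdot,\eta))<0<\Theta(u^L(\cdot,\eta)).\]
By connectedness, $\Theta(u^s(\cdot,\eta))=0$ for some $s$. For this solution, Lemma \ref{slices}(i) and the monotonicity of the energy give $E>\sigma+\eta_1$ on $[0,\eta]$. The times at which $\e^2D>\eta_2$ have measure at most $\e^2/\eta_2$. At all other times in $(0,\eta]$, Lemma \ref{slices}(ii) applies.
\end{proof}

\section{Limit flows and interfaces}\label{sec:limit}

We now show that an oscillating layer cannot keep pace with the circle, or cylinder, of radius $\sqrt{1-2t}$. Call a solution on $\R^2$ or $M_\ell$ \emph{$h$-fine} if $\rho(u)$ depends only on $r$, $t$ and one of the variables $\theta,z$, and is $h$-periodic in that variable. Let
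\[A_\lambda(t)=\{3/4\leq r^2+2t\leq1+\lambda\}.\]

\begin{prop}\label{slow}
Fix a potential. Let $u_j$ be $h_j$-fine solutions, on $\R^2$ or on $M_{\ell_j}$, with $\e_j,h_j\to0$ and $E(0)\leq1$. Suppose that $e(\cdot,0)$ is supported in $\{|r-1|\leq o(1)\}$. Then for $T\leq\frac18$ and $0<\lambda\leq\frac14$,
\[\limsup_j\int_0^T\!\!\int_{A_\lambda(t)}\tau\,dt\leq\lambda.\]
\end{prop}

\begin{proof}
Let $P=r\langle e-\e|u_r|^2\rangle$. The mean of the radial component of \eqref{stress} is
\begin{equation}\label{radial}
\partial_rP=\langle e-\tau\rangle-r\langle\e\,u_t\cdot u_r\rangle.
\end{equation}
Integrating from $r=\infty$, we get $|P|\leq C(1+\sqrt D)$ for $r\geq\frac12$.\medskip

\noindent\textbf{Claim.} If $s=(h_j+\e_j)^{1/3}$ is small, then $\int_{1/2}^2|P|\,dr\leq Cs(1+\sqrt D)$.\smallskip

We have $\rho(u)^2\leq C\e e$ and $|\nabla\rho(u)^2|\leq Ce$. Hence on the circle or cylinder of radius $r\leq2$ we have $\sup\rho(u)^2\leq C(h_j+\e_j)\langle e\rangle$. So the radii in $[\frac12,2]$ at which $\sup\rho(u)\geq s$ have measure at most $Cs$, and there we use the pointwise bound on $P$. The other radii contribute at most $\int_{\{\rho(u)<s\}}e$. To estimate this integral, define near each well $p$
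\[Y(u)=\min\big\{\rho,\ s,\ 2s(1-\rho/\rho_*)\big\}\frac{u-p}{\rho}\qquad\text{for }\rho=|u-p|\leq\rho_*,\]
and let $Y=0$ elsewhere. On $\{\rho<s\}$ we have $DY=\mathrm{Id}$ and $Y\cdot\nabla W\geq cW$. Everywhere, $DY\geq-Cs$, $Y\cdot\nabla W\geq0$ and $|Y|\leq\rho$. Testing \eqref{PAC} with $\e Y(u)$ gives $\int_{\{\rho(u)<s\}}e\leq Cs+C\e\sqrt D$, which proves the claim.\medskip

Let $f$ be smooth, constant on $(-\infty,\frac12]$ and zero on $[1+2\lambda,\infty)$, with $-1\leq f'\leq0$ and $f'=-1$ on $[\frac34,1+\lambda]$. The function $\phi=f(r^2+2t)$ satisfies $\phi_t=\phi_r/r=2f'$. Thus \eqref{energy} and \eqref{radial} give
\[\frac d{dt}\int\phi e=-\int\phi\,\e|u_t|^2+2\int f'\tau-\int_{1/2}^2\phi_{rr}P\,dr.\]
We integrate over $[0,T]$. The last term tends to zero by the claim, and $\int\phi e\leq2\lambda+o(1)$ at $t=0$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
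Take the solutions of Proposition \ref{threshold} and pass to a convergent subsequence. The measure $\mu_0$ is supported on the unit circle and is rotation invariant, which gives (i). Choose $\lambda<\eta\,\eta_2/2$. Since $\tau\leq2e$, Propositions \ref{threshold} and \ref{slow} give
\[\liminf_j\int_0^\eta\!\!\int_{N\cap\{r^2+2t\geq1+\lambda\}}e\,dt>0.\]
The sets of integration are compact, so Fatou's lemma gives (ii). The last assertion follows from the avoidance principle.
\end{proof}

\section{Symmetries and proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec:sym}

\subsection{Equivariant maps}
Both potentials are invariant under the action of $O(2)$ on $(u_2,u_3)$. So, for an integer $n\geq1$, the flow preserves the class of maps
\begin{equation}\label{ansatz}
u=(v,\ w\cos n\theta,\ w\sin n\theta),\qquad q=(v,w)=q(r,z).
\end{equation}
It also preserves the bound $|u|\leq1$. We fix $\kappa>0$ and take $\e=\kappa/n$. Writing $W(q)=W(v,w,0)$, we have
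\begin{equation}\label{reduced}
\tau=\frac{\kappa^2w^2}{\e r^2},\qquad q_t=q_{rr}+\frac{q_r}r+q_{zz}-\frac1{\e^2}\Big(\nabla W(q)+\frac{\kappa^2}{r^2}(0,w)\Big).
\end{equation}
Until Section \ref{sec:stationary}, $W$ is the potential of Theorem \ref{thm2}, and $V(q)=W(q)+\frac12\kappa^2w^2$.

Let $\Psi(s)=\frac12s^2-\frac14s^4$. Then $|\nabla\Psi(|u|)|\leq\sqrt{2W}$, with equality on the axis $\{w=0\}$, so $d_W(0,\pm a)=\frac14$. Going from $-a$ to $a$ through $0$ therefore costs $\frac12$. For $\kappa<\frac15$, the unit half circle is cheaper:
\begin{equation}\label{cheap}
d_V(-a,a)\leq2\sqrt{1/100+\kappa^2}<\tfrac12.
\end{equation}

On the unit disc write $v=|q|\sin\vartheta$, with $|\vartheta|\leq\frac\pi2$. Define $\psi=\Psi(|q|)\sin(\frac32\vartheta)$ for $|\vartheta|\leq\frac\pi3$, and $\psi=\Psi(|q|)\operatorname{sign}\vartheta$ otherwise. Then $\psi(0)=0$, $\psi(\pm a)=\pm\frac14$, $|\psi|\leq\frac14$, and
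\begin{equation}\label{psi}
|\nabla\psi|\leq\sqrt{2W}\ \text{ if }|w|\leq\tfrac14,\qquad|\nabla\psi|\leq\sqrt{2W}+4|w|\leq C\sqrt W\ \text{ everywhere}.
\end{equation}
Indeed, if $|w|\leq\frac14$ then either $|\vartheta|\geq\frac\pi3$ or $|q|\leq\frac12$, and $\frac32\Psi(s)/s\leq\Psi'(s)$ for $s\leq\frac12$. Elsewhere we use $|\nabla\psi|\leq1$.

The following lemma takes the place of the gap in Lemma \ref{bloch}.

\begin{lem}\label{sard}
For almost every $\kappa>0$, every finite family of connections of $V$ with total energy $\frac12$ lies in $\{w=0\}$.
\end{lem}

\begin{proof}
Fix the number of paths and their end points; there are countably many choices. The families of finite energy paths $q_i=(v_i,w_i)$ form a separable affine Hilbert space. On the open set where $S=\sum_i\int w_i^2\,dx>0$, consider the smooth function $K=(1-2\sum_iJ_W(q_i))/S$. A family with $S>0$ has total $V$-energy $\frac12$ exactly when $K=\kappa^2$, and then $dK=-\frac2S\,d\sum_iJ_V$. So each exceptional $\kappa^2$ is a positive critical value of $K$.

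At such a critical point, $d^2K=-\frac2S\,d^2\sum_iJ_V$. This is Fredholm, because the wells are nondegenerate. By Lyapunov--Schmidt reduction, the critical values of $K$ near that point are critical values of a smooth function of finitely many variables. Sard's theorem and separability conclude the proof.
\end{proof}

We fix such a $\kappa\in(0,\frac15)$. Let $0<\ell\leq\alpha\leq\frac14$, and define
\[\omega=\min\{(|r-1|-\ell)_+,1\},\qquad F(z)=\int_0^\infty(e-\e|u_z|^2)\,r\,dr.\]
For an interval $I$ of length $\e$, write $[f]_I=\e^{-1}\int_I\int_0^\infty f\,r\,dr\,dz$. All solutions below have the form \eqref{ansatz} and satisfy $|u|\leq1$ and $|\nabla u|\leq C/\e$. Unless we say otherwise, constants do not depend on $\alpha$ or $\ell$.

\begin{lem}\label{window}
There is $\eta\in(0,\frac14)$ with the following property. Suppose that $\e,\ell\leq\eta$, and that at some positive time
\[F\geq\tfrac12-\eta\ \text{ on }I,\qquad[(1+\omega)e]_I\leq\tfrac12+\eta,\qquad[\e^3|u_t|^2]_I\leq\eta.\]
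Then $|w|\leq\frac14$ on $\{z\in I,\ r\geq\frac14\}$ at that time.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$. The first two hypotheses give $[\omega e+\e|u_z|^2]_I\leq2\eta$. In particular, the region $\{|r-1|\geq2\sqrt\eta\}$ contributes at most $2\sqrt\eta$ to $[e]_I$. By the gradient bound, $\rho(u)\to0$ uniformly on the part of this region where $r\geq\frac14$.

Let $I=[z_0,z_0+\e]$, $U_j(x,y)=q(1+\e x,z_0+\e y)$ and $R_j=2\sqrt\eta/\e$. By \eqref{reduced}, Lemma \ref{split} applies with $H=1$. The total energy of the resulting connections is at least $\frac12$, by the first hypothesis and the inequality $F\leq\int e\,r\,dr$. It is at most $\frac12$, by the second hypothesis and an exhaustion of $(0,1)$ by closed intervals. By Lemma \ref{sard}, the connections lie in $\{w=0\}$. Lemma \ref{split}(ii) and the gradient bound then give $w\to0$ uniformly on $\{|x|\leq2R_j\}$, a contradiction.
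\end{proof}

\subsection{A calibration and the initial data}
From now on $\eta$ is given by Lemma \ref{window}. Let $\psi_+=\max\{\psi,0\}$, $\psi_-=\min\{\psi,0\}$ and $\zeta=(1-2\omega)_+$. We extend the unit normals of the two interfaces of $\chi_0$ by
\[\xi_-=\zeta\,\partial_r,\qquad\xi_+=\zeta\,(1+g'^2)^{-1/2}(\partial_r-g'\partial_z).\]
Then $|\xi_\pm|\leq1$ and $|\dv\xi_\pm|\leq C\alpha/\ell$. Put
\[\Lambda=\xi_+\cdot\nabla\psi_+(q)+\xi_-\cdot\nabla\psi_-(q),\qquad B(t)=\int\Lambda-\int(1+\omega)e.\]
Integrating by parts in $\int\Lambda$ and using \eqref{cont}, we obtain
\begin{equation}\label{Bprime}
B'\geq D-C\alpha\ell^{-1}\sqrt D.
\end{equation}

\begin{lem}\label{static}
Let $\alpha$ be small in terms of $\eta$, and let $\e\leq\eta$. Suppose that at some positive time
\[E\leq\frac12+\frac\eta4,\qquad\int\Big(e-\frac\e2|u_z|^2\Big)\geq\frac12-\frac\eta8,\qquad D\leq\frac{\eta^2}{8\ell^2}.\]
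Then $B\leq\e^2/\ell^2$ at that time.
\end{lem}

\begin{proof}
By the first two hypotheses, the mean of $F$ is at least $\frac12-\frac\eta2$. By \eqref{stress} we have $F'=-\int\e\,u_t\cdot u_z\,r\,dr$, so the oscillation of $F$ is at most $\ell\sqrt{2D}\leq\frac\eta2$. Thus $F\geq\frac12-\eta$ everywhere.

The function $r\zeta$ is supported in $[\frac14,2]$, increases up to its maximum $1+\ell$, and then decreases. Since $\psi_\pm$ have oscillation $\frac14$, integration by parts gives $\int r\zeta\,\partial_r\psi_\pm\,dr\leq\frac14(1+\ell)$ for every $z$. Together with $|g'|\leq C\alpha$, this yields
\begin{equation}\label{Lbound}
[\Lambda]_I\leq\tfrac12(1+\ell)+C\alpha[e]_I
\end{equation}
for every interval $I$ of length $\e$. We distinguish three cases.
\begin{itemize}
\item If $[(1+\omega)e]_I>\frac12+\eta$, then \eqref{Lbound} gives $[\Lambda]_I\leq[(1+\omega)e]_I$ for small $\alpha$.
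\item If $[(1+\omega)e]_I\leq\frac12+\eta$ and $[\e^3|u_t|^2]_I\leq\eta$, then Lemma \ref{window} and \eqref{psi} give $\Lambda\leq e$ pointwise for $z\in I$.
\item In the remaining case, $[\Lambda]_I\leq1$ by \eqref{Lbound}. This case occurs for a fraction at most $\e^2D/\eta\leq\e^2/\ell^2$ of the positions of $I$.
\end{itemize}
Averaging over the position of $I$ proves the lemma.
\end{proof}

Let $\cE_0=\cE(\chi_0)/(2\pi\ell)$ be the normalized energy of $\chi_0$. Explicitly,
\[\cE_0=\frac1{4\ell}\int_0^\ell\Big(1+(1+g)\sqrt{1+g'^2}\Big)dz\leq\frac12+C\alpha^2.\]

\begin{lem}\label{data}
Given $\alpha$ and $\ell$, there are well-prepared initial data of the form \eqref{ansatz}, converging to $\chi_0$, such that for all small $\e$: $|u|\leq1$, $|\nabla u|\leq C/\e$, $u=\chi_0$ on $\{|r-1|\geq\ell\}$, and $B(0)>\e^2/\ell^2$.
\end{lem}

\begin{proof}
By \eqref{cheap}, there is a Lipschitz path $b$ in the unit disc from $-a$ to $a$, constant near $\pm\infty$, with $J_V(b)<\frac12$. For small $s>0$ choose a $1$-Lipschitz function $\beta:\R\to[0,1]$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, with $J_W(\beta a)\leq\frac14+s^2$. Let $g_s=(g-s^2)_+$ and $k(z)=\min\{1,\e^{-1}\dist(z,\{g_s>0\})\}$, and define
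\[q=(1-k)\Big[\beta\Big(\frac{r-1-g_s}{\e\sqrt{1+g'^2}}\Big)-\beta\Big(\frac{1-r}\e\Big)\Big]a+k\,b\Big(\frac{r-1}\e\Big).\]
The first three properties hold when $\e$ is small in terms of $s$.

In the rest of the proof, constants may depend on $\alpha$ and $\ell$. Let $\e\to0$ with $s$ fixed. Then $q$ converges to the partition defined by $g_s$, which differs from $\chi_0$ on a set of measure at most $Cs^2$. Since $\xi_\pm$ are the normals of the interfaces of $\chi_0$, we get $\lim\int\Lambda\geq\cE_0-Cs^2$. The region $\{0<k<1\}$ carries energy $O(\e)$. The set $\{g_s=0\}$ has length at least $cs$, and over it two layers of total cost at least $\frac12$ are replaced by one of cost $J_V(b)$. Hence $\limsup E\leq\cE_0-cs+Cs^2$. As $\omega e=0$, we find $B(0)\geq cs$ for small $s$ and then small $\e$. Now let $s\to0$ sufficiently slowly with $\e$. The energies converge to $\cE_0$ by lower semicontinuity.
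\end{proof}

\subsection{Spreading of the layer}

\begin{prop}\label{drop}
Let $\alpha$ be small in terms of $\eta$, and let $\ell\leq\alpha$. For all small $\e$, the solution with the data of Lemma \ref{data} satisfies $E(t)\leq\frac12-\alpha^2$ for $t\geq8\ell^2/\eta^2$.
\end{prop}

\begin{proof}
We have $E(0)\leq\frac12+C\alpha^2\leq\frac12+\frac\eta4$. Let $t_*$ be the first time at which
\[\int\Big(e-\frac\e2|u_z|^2\Big)\leq\frac12-\frac\eta8.\]
If $0<t<t_*$ and $B(t)>\e^2/\ell^2$, then Lemma \ref{static} gives $D>\eta^2/(8\ell^2)$, and then $B'>0$ by \eqref{Bprime} for small $\alpha$. Since $B(0)>\e^2/\ell^2$, it follows that
\begin{equation}\label{fast}
D>\eta^2/(8\ell^2)\quad\text{on }(0,t_*).
\end{equation}
In particular, $t_*\leq8\ell^2/\eta^2$.

Next we show that the interfaces have moved by the time $t_*$. On $Z=\{z:\dist(z,\ell\Z)\geq\eta\ell/32\}$ we have $g\geq c\eta^2\alpha\ell$. For $z\in Z$, let $\varphi(\cdot,z)$ be the piecewise linear function with values $0,-1,1,0$ at $r=\frac12,1,1+g,2$. Let $\varphi=0$ elsewhere. Then $|\varphi|\leq r$ and $|\varphi_r|\leq C/(\eta^2\alpha\ell)$, and
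\[X(t):=\frac1\ell\int_0^\ell\!\!\int\varphi\,\partial_r\Psi(|q|)\,dr\,dz\leq\int\Big(e-\frac\e2|u_z|^2\Big).\]
As $\e\to0$ we have $X(0)\to\frac12-\frac\eta{32}$. So $X(0)-X(t_*)\geq\frac\eta{16}$ for small $\e$. On the other hand, integration by parts and \eqref{cont} give $|X'|\leq C\sqrt D/(\eta^2\alpha\ell)$. Thus $\int_0^{t_*}\sqrt D\,dt\geq c\eta^3\alpha\ell$. By \eqref{fast},
\[E(0)-E(t_*)\geq\frac\eta{3\ell}\int_0^{t_*}\sqrt D\,dt\geq c\eta^4\alpha.\]
Therefore $E(t_*)\leq\frac12+C\alpha^2-c\eta^4\alpha\leq\frac12-\alpha^2$ for small $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\alpha$ as in Proposition \ref{drop}, and let $\delta=\alpha^2/2$ and $\ell<\delta/2$. For an interval $I$ of radii, let $\psi_I(t)$ be the mean of $\langle\psi(q)\rangle$ over $I$. By \eqref{cont}, there is $T\in(0,\delta/4)$, independent of $\ell$ and $\e$, such that
\begin{equation}\label{means}
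\psi_{[1-\delta,1-\delta/2]}\leq-\frac14+\frac\delta4\quad\text{and}\quad\psi_{[3/2,2]}\geq\frac14-\frac\delta4\qquad\text{on }[0,T].
\end{equation}
We take $\ell$ so small that $8\ell^2/\eta^2\leq T/2$. Then $E\leq\frac12-2\delta$ on $[T/2,T]$.\medskip

\noindent\textbf{Claim.} There is $c_1>0$, independent of $\ell$ and $\e$, such that if $t\in[T/2,T]$, $1-\frac\delta2\leq r_1<r_2\leq2$ and $\psi_{[r_1,r_2]}(t)\geq\frac14-\frac\delta4$, then $\int_A\tau\geq c_1$, where $A=\{1-\delta\leq r\leq r_2\}$.\smallskip

Let $\varphi(r)$ be piecewise linear, with values $0,1-\delta,1-\delta,0$ at $1-\delta,1-\frac\delta2,r_1,r_2$, and zero elsewhere. Then $0\leq\varphi\leq r$. By \eqref{means}, \eqref{psi}, \eqref{reduced} and the Cauchy--Schwarz inequality,
\[\frac12-\delta\leq\frac{(1-\delta)^2}2\leq\int\varphi\,\partial_r\langle\psi(q)\rangle\,dr\leq E+4\int_A|w||q_r|\leq\frac12-2\delta+C\Big(\int_A\tau\Big)^{1/2}.\]
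This proves the claim.\medskip

Taking $[r_1,r_2]=[\frac32,2]$, we get $\int\tau\geq c_1$ on $[T/2,T]$. For each well $p$, the function $d_W(u,p)$ does not depend on $\theta$, so $|\nabla d_W(u,p)|\leq e-\tau/2$. Now (ii) follows from the lower bound recalled in Section \ref{sec:prelim} and Fatou's lemma.

To prove (i), fix $0<\lambda<\min\{c_1T/2,1/4\}$. Suppose that, for arbitrarily small $\ell$, some subsequential limit has $\chi(\cdot,t)=a$ a.e.\ in $\{r^2+2t>(1+\ell)^2\}$ for all $t\in(0,T]$. Let
\[r_1=\sqrt{1+\lambda/2-2t},\qquad r_2=\sqrt{1+\lambda-2t}.\]
Once $(1+\ell)^2<1+\lambda/2$, we have $\psi_{[r_1,r_2]}(t)\to\frac14$ along that subsequence, uniformly on $[T/2,T]$. By the claim, we can choose $\e\leq\ell$ for which
\[\int_0^T\!\!\int_{A_\lambda(t)}\tau\,dt\geq c_1T/2>\lambda.\]
These solutions are $\ell$-fine. Letting $\ell\to0$, we contradict Proposition \ref{slow}.
\end{proof}

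\subsection{Stationary solutions}\label{sec:stationary}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $\kappa=\frac13$ and $\gamma(r)=\frac19(1+r^{-2})$. For maps of the form \eqref{ansatz} we have $e=\frac\e2|\nabla q|^2+\frac1\e V_{\gamma(r)}(q)$. On $[1,2]$ let $G(r)=r\,\sigma(\gamma(r))>\frac12$, and choose $h$ with $h'=(4G^2-1)^{-1/2}$. In the $(r,z)$-plane put
\[\Omega'=\{1<r<2,\ |z-h(r)|<1\},\qquad\Gamma=\{z=h(r)\}\cap\Omega'.\]
Let $\Omega$ and $\Sigma$ be obtained by rotating these sets. The mean curvature of $\Sigma$ is
\[\frac1r\Big(\frac{rh'}{\sqrt{1+h'^2}}\Big)'=\frac1r\Big(\frac1{2\sigma(\gamma(r))}\Big)'>0.\]

Let $q_\e$ minimize $\iint_{\Omega'}e\,r\,dr\,dz$ among maps with the same boundary values as
\[q^0_\e=b^+_{\gamma(r)}\Big(\frac{z-h(r)}{\e\sqrt{1+h'(r)^2}}\Big).\]
By projection onto the unit disc we may assume $|q_\e|\leq1$. The corresponding map $u$ is a smooth solution of $\e^2\Delta u=\nabla W(u)$ in $\Omega$. Comparison with $q^0_\e$ gives
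\begin{equation}\label{upper}
\limsup_{\e\to0}\iint_{\Omega'}e\,r\,dr\,dz\leq\int_\Gamma G\,d\cH^1.
\end{equation}

Let $d_\pm(r,q)=d_{V_{\gamma(r)}}(q,\pm a)$ and $\Phi=d_-/(d_-+d_+)$. By Lemma \ref{bloch}, $|\nabla_q\Phi|\leq\sqrt{2V_{\gamma(r)}}/\sigma(\gamma(r))$. Since $\log d_\pm$ is uniformly Lipschitz in $r$, we also have $|\partial_r\Phi|\leq C\Phi(1-\Phi)\leq C\rho(q)$. So $f_\e=\Phi(r,q_\e)$ satisfies
\begin{equation}\label{lower}
G|\nabla f_\e|\leq r\,e+C\rho(q_\e),
\end{equation}
and $\rho(q_\e)\to0$ in $L^2$.

Let $\nu=(-h',1)/\sqrt{1+h'^2}$. The planar field $G\nu=(-\frac12,\sqrt{G^2-1/4})$ is divergence free, and the boundary values of $f_\e$ converge to those of $\mathbf 1_{\{z>h\}}$. Hence $\iint G\nu\cdot\nabla f_\e\to\int_\Gamma G\,d\cH^1$. With \eqref{upper} and \eqref{lower}, this shows that $|\nabla f_\e|-\nu\cdot\nabla f_\e\to0$ in $L^1$. So the derivative of $f_\e$ along the vertical translates of $\Gamma$ tends to zero in $L^1$. Integrating from $r=1$, we get $f_\e\to\mathbf 1_{\{z>h\}}$ in $L^1(\Omega')$.

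By \eqref{lower} and lower semicontinuity, every limit of $e\,r\,dr\,dz$ is at least $G\,\cH^1|_\Gamma$. By \eqref{upper}, equality holds. Thus $e\,dx\to\sigma(\gamma(r))\,\cH^2|_\Sigma$ in $\Omega$. Finally, by the constancy theorem \cite[Section 41]{Sim}, a stationary $2$-varifold supported in $\Sigma$ is a constant multiple of $\Sigma$. Since $\Sigma$ is not minimal, the constant is zero.
\end{proof}

\subsection{Final remarks}
The dimensions of the domain and target in Theorem \ref{thm1} are the lowest possible, and by \cite{Bet} so is the dimension of the domain in Theorem \ref{thm3}. Theorem \ref{thm2} is consistent with \cite{FM}, since the two initial interfaces touch and a new interface is created between $-a$ and $a$.

In all our examples, some pair of wells is joined by more than one minimizing connection. We do not decide what happens for potentials whose connections are unique, nor for well-prepared data in the plane.

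\end{document}
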